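\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\cF{{\mathcal F}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\jx{\langle x\rangle}

\begin{document}

\title[Gibbs measures with polynomial potential]
{Isoperimetry and uniform spectral bounds\\ for Gibbs measures with polynomial potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A probability measure $Z^{-1}e^{-V}dx$ satisfies a Poincar\'e or a logarithmic Sobolev inequality only if its tails are exponential or Gaussian. The known converse statements need a condition on the Hessian of $V$, and they fail for general smooth potentials. In this paper, by cutting the epigraph of $V$ into pieces on which the measure becomes log-concave in logarithmic coordinates, we prove the converse for every polynomial. More precisely, we find the optimal order of the isoperimetric inequality for every polynomial with $e^{-V}$ integrable, coercive or not. We also obtain a bound which is independent of the coefficients of $V$, and hence of the temperature. On a ball, $e^{-V}dx$ is a sum of at most $N$ measures satisfying Cheeger's inequality, and the Neumann eigenvalues of $-\Delta+\nabla V\cdot\nabla$ satisfy $\lambda_k\ge ck^{2/n}$ for $k\ge N$. Here $N$ and the constants depend only on the ball and on the degree of $V$.
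\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Consider the diffusion operator and its invariant measure,
\begin{equation}\label{1.1}
L=-\Delta+\nabla V\cdot\nabla,\qquad d\mu=Z^{-1}e^{-V(x)}dx,\qquad Z=\int_{\RR^n}e^{-V}dx<\infty .
\end{equation}
The operator $L$ is unitarily equivalent to the Witten Laplacian $-\Delta+\frac14|\nabla V|^2-\frac12\Delta V$. Exponential convergence of $e^{-tL}$ to equilibrium, in variance and in entropy, is equivalent respectively to the Poincar\'e and logarithmic Sobolev inequalities
\begin{align}
\int\Big(f-\int f\,d\mu\Big)^2d\mu&\le C\int|\nabla f|^2d\mu,\label{PI}\\
\int f^2\log\frac{f^2}{\int f^2d\mu}\,d\mu&\le C\int|\nabla f|^2d\mu .\label{LSI}
\end{align}
We refer to \cite{BGL} for the general theory.

Inequality \eqref{PI} forces $e^{\varepsilon|x|}$ to be $\mu$-integrable for some $\varepsilon>0$, and \eqref{LSI} does the same for $e^{\varepsilon|x|^2}$. These conditions are far from sufficient for smooth $V$. Indeed, one can add to $|x|^2$ a sequence of higher and higher walls, which improves the tails and destroys \eqref{PI}. Converse statements have therefore been proved under additional hypotheses. Convex potentials always satisfy \eqref{PI}, see \cite{KLS,Bobkov}. Wang \cite{Wang} obtained \eqref{LSI} from a lower bound on $\nabla^2V$ and sufficiently strong Gaussian integrability. Under curvature hypotheses of the same kind, E.~Milman \cite{Mil1,Mil2} showed that concentration implies isoperimetry. The Lyapunov criteria of \cite{BBCG} apply when, for instance, $x\cdot\nabla V$ is large at infinity, or $|\nabla V|^2$ dominates $\Delta V$.

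A polynomial in several variables need not satisfy any of these hypotheses. It may have curved valleys which become narrower and narrower at infinity. There the Hessian is much larger than $|\nabla V|^2$, and it is not bounded below. The problem of deciding which polynomials satisfy \eqref{PI} was studied by Helffer and Nier \cite{HN1,HN2}. Their main sufficient condition is that none of the polynomials obtained by rescaling $V$ at infinity has a local minimum, and this excludes narrow valleys. Further criteria, in terms of the eigenvalues of the Hessian, were given by Li \cite{Li}. To our knowledge, no necessary and sufficient condition has been published, either for \eqref{PI} or for \eqref{LSI}.

We need some notation to state the results. Let $V$ be a real polynomial and set
\[
m(r)=\min_{|x|=r}V(x).
\]
This function is semi-algebraic, so there are two possibilities. Either $m$ is bounded above, and we call $V$ \emph{non-coercive}. Or $m(r)/r^p$ has a finite positive limit for some rational $p>0$, and we call $V$ \emph{coercive of order $p$}. Define the tail function and its inverse by
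\[
T(r)=\mu(\{|x|>r\}),\qquad T(R(a))=a,\quad 0<a<1 .
\]
The weighted perimeter of a Borel set $A$ is $P(A)=Z^{-1}\int e^{-V}d|D1_A|$, with $P(A)=\infty$ if $A$ does not have locally finite perimeter. We write $\jx=(1+|x|^2)^{1/2}$, and $X\approx Y$ means $C^{-1}Y\le X\le CY$.

The first result says that the tails alone determine the isoperimetric inequality.

\begin{theo}\label{theo1}
{\bf (Isoperimetric inequality)}

Let $V$ be a real polynomial on $\RR^n$ such that $e^{-V}$ is integrable. There is $c>0$ such that every Borel set $A$ with $a=\mu(A)\in(0,\frac12]$ satisfies
\begin{equation}\label{iso}
P(A)\ge
\begin{cases}
c\,a\,\big(\log\frac1a\big)^{1-\frac1p}&\text{if $V$ is coercive of order $p$},\\[3pt]
c\,a/R(a)&\text{if $V$ is non-coercive}.
\end{cases}
\end{equation}
Both bounds are of optimal order: the reverse inequality holds, with another constant, for $A=\{|x|>r\}$ along a sequence $r\to\infty$.
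\end{theo}

\begin{coro}\label{coro1}
Let $V$ be as in Theorem \ref{theo1}, and let $q=1$ or $q=2$. The following are equivalent.

{\rm(1)} $\mu$ satisfies \eqref{PI} if $q=1$, respectively \eqref{LSI} if $q=2$.

{\rm(2)} $\int e^{\varepsilon|x|^q}d\mu<\infty$ for some $\varepsilon>0$.

{\rm(3)} $V(x)\ge c|x|^q-C$ for some constants $c,C>0$.
\end{coro}

\begin{rema}
The potential $|x|^2+Q(x)$ satisfies \eqref{LSI} for every non-negative polynomial $Q$. The potential $x_1^2+(x_2-x_1^j)^2$ is coercive of order $2/j$. It satisfies \eqref{PI} but not \eqref{LSI} when $j=2$, and neither when $j\ge3$. The potential $x_1^2(1+x_2^2)^2$ is non-coercive with $T(r)\approx1/r$ at infinity, so that $P(A)\ge c\,\mu(A)^2$.
\end{rema}

The constant in \eqref{iso} must depend on the coefficients of $V$, as a deep double well shows. However, a polynomial of given degree has a bounded number of wells. One may therefore ask whether it has a bounded number of slow modes, however degenerate the wells and however narrow the passages between them. The second result shows that this is so.

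Throughout the paper, \emph{subanalytic} means globally subanalytic, that is, definable in the structure $\RR_{\rm an}$. This class contains the semi-algebraic sets and functions, as well as the restrictions to compact cubes of functions analytic near them. It is stable under Boolean operations, projections and composition. A \emph{subanalytic family} $(\Omega_b,V_b)$, where $b$ ranges over a subset of some $\RR^m$, consists of non-empty open sets $\Omega_b\subset\RR^n$ and functions $V_b:\Omega_b\to\RR$ such that $\{(b,x):x\in\Omega_b\}$ and $(b,x)\mapsto V_b(x)$ are subanalytic. For $k\ge0$ put
\[
\lambda_k(b)=\inf_{H}\ \sup_{0\ne f\in H}\
\frac{\int_{\Omega_b}|\nabla f|^2e^{-V_b}dx}{\int_{\Omega_b}f^2e^{-V_b}dx},
\]
where $H$ runs over the subspaces of dimension $k+1$ of $C^1(\Omega_b)\cap L^2(e^{-V_b}dx)$. For smooth $V_b$, these are the Neumann eigenvalues of $L$ on $\Omega_b$.

\begin{theo}\label{theo2}
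{\bf (Uniform spectral bound)}

Let $(\Omega_b,V_b)$ be a subanalytic family such that each $\Omega_b$ has finite diameter $D_b$ and each $e^{-V_b}$ is integrable on $\Omega_b$. There are constants $N$ and $C$, independent of $b$, with the following properties.

{\rm(1)} The measure $e^{-V_b}dx$ on $\Omega_b$ is a sum of at most $N$ non-negative measures $\nu_i$ such that
\begin{equation}\label{cheeger}
\inf_{c\in\RR}\int|f-c|\,d\nu_i\le CD_b\int|\nabla f|\,d\nu_i,\qquad f\in C^1(\Omega_b).
\end{equation}

{\rm(2)} For all $k\ge N$,
\begin{equation}\label{weyl}
\lambda_k(b)\ge\frac{k^{2/n}}{C\,D_b^2}.
\end{equation}
\end{theo}

\begin{rema}
The polynomials of degree at most $d$ on the balls of $\RR^n$ form one subanalytic family, so in this case $N$ and $C$ depend only on $n$ and $d$. Another example is $V=U/\varepsilon$, $\varepsilon>0$, where $U$ is any real analytic function on the torus, viewed on a fundamental cube. Periodic eigenvalues dominate Neumann eigenvalues, so \eqref{weyl} holds on the torus uniformly in the temperature $\varepsilon$. The order $k^{2/n}$ is attained by $V=0$. The proof gives no explicit values for $N$ and $C$.
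\end{rema}

We now recall the work closest to Theorem \ref{theo2}. Without a potential, Gromov \cite{Gromov} bounded the number of small eigenvalues of a semi-algebraic set in terms of its degree, and we claim no novelty for $V=0$. Poincar\'e's inequality on a fixed bounded connected subanalytic domain is proved in \cite{VV}. The new point is the weight $e^{-V}$, whose oscillation is not bounded in terms of the degree. For a fixed potential at low temperature, the exponential rate of the spectral gap is given in \cite{HKS}. The small eigenvalues are computed sharply for Morse functions in \cite{HKN}, and on the exponential scale for very general functions in \cite{LNV}. A decomposition as in Theorem \ref{theo2}(1) is the type of hypothesis under which multimodal measures are sampled in \cite{KLV}.

The proofs rest on two known theorems. One is the preparation theorem for subanalytic functions of Parusi\'nski \cite{Par} and Lion--Rolin \cite{LR}. The other is the isoperimetric inequality for the cross-ratio distance of Lov\'asz and Vempala \cite{LV}. Our charts are close in spirit to the cells of Binyamini and Novikov \cite{BN}. The idea of obtaining an Euler-type vector field from a monomial form of the potential goes back to Palamodov \cite{Pal}. Proposition \ref{prop-moment} below is a $U$-bound in the sense of \cite{HZ}, and the passage from such bounds to isoperimetry was developed in \cite{IKZ}.

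The paper is arranged as follows. In Section \ref{s2} we decompose the epigraph of $V$ into images of convex sets, on which the Jacobian is log-affine up to a constant factor. In Section \ref{s3} we deduce a weighted Cheeger inequality and the gain of a factor $V$, and we prove Theorem \ref{theo1} and Corollary \ref{coro1}. In Section \ref{s4} we use the cross-ratio distance to make the constants uniform, and we prove Theorem \ref{theo2}.

\section{Convex parametrization}\label{s2}

This section contains the tools for both theorems. All constants $N$ and $C$ in it may depend on the given subanalytic data, but never on the parameter $b$.

\subsection{Estimates on convex sets}

Let $K\subset\RR^k$ be open and convex. For $u\in K$ and $\xi\in\RR^k$ set
\[
|\xi|_u=\sup\Big\{\frac{|\nabla\ell\cdot\xi|}{\ell(u)}\ :\ \ell\text{ affine and positive on }K\Big\}.
\]
This is the reciprocal of $\sup\{s>0:u\pm s\xi\in K\}$. It increases when $K$ is replaced by a convex open subset. If a linear projection $\pi$ maps $K$ into an open convex set $K'$, then $|\pi\xi|_{\pi u}\le|\xi|_u$.

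\begin{lemm}\label{lemm-convex}
Let $\nu$ be a finite measure on $K$ with a positive log-concave density, and let $F\in C^1(K)$.

{\rm(1)} If $|\nabla F(u)\cdot\xi|\le G(u)|\xi|_u$ for all $u$ and $\xi$, then
\[
\inf_c\int|F-c|\,d\nu\le2\int G\,d\nu .
\]

{\rm(2)} There is $C_\nu<\infty$ such that $\inf_c\int|F-c|\,d\nu\le C_\nu\int|\nabla F|\,d\nu$.
\end{lemm}

\begin{proof}
Part (2) is Cheeger's inequality for log-concave measures \cite{KLS,Bobkov}.

For (1), exhaust $K$ by convex bodies. The medians of $F$ on these bodies stay bounded, so by Fatou's lemma we may assume that $K$ is bounded, $F$ is Lipschitz and $\nu(K)=1$. If the chord of $K$ through $u,u'$ has endpoints $p,q$, in the order $p,u,u',q$, put
\[
d_K(u,u')=\frac{|u-u'|\,|p-q|}{|p-u|\,|u'-q|}.
\]
The theorem of Lov\'asz and Vempala \cite{LV} states that, for disjoint measurable sets $S_1,S_2\subset K$,
\[
\nu\big(K\setminus(S_1\cup S_2)\big)\ge d_K(S_1,S_2)\,\nu(S_1)\,\nu(S_2).
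\]
The Hilbert distance $\log(1+d_K)$ is at most $d_K$. Hence every Borel set $S$ has outer Minkowski content at least $\nu(S)(1-\nu(S))$ for this distance. The Finsler norm of the Hilbert distance is at least $|\xi|_u$, so the slope of $F$ is at most $G$. The coarea inequality in metric spaces \cite{BH} now gives
\[
\int G\,d\nu\ge\int_\RR\nu(F>s)\big(1-\nu(F>s)\big)\,ds\ge\frac12\int|F-c|\,d\nu,
\]
where $c$ is a median of $F$.
\end{proof}

\subsection{Monomial functions}

We say that $F\in C^1(K)$ belongs to $\cL$ if
\[
|F|\le C,\qquad|\nabla F(u)\cdot\xi|\le C\min\{|\xi|,|\xi|_u\}.
\]
We say that $\varphi$ belongs to $\cM$ if either $\varphi\equiv0$, or
\[
\varphi=\pm\exp(\ell+F),\qquad\ell\text{ affine},\quad|\nabla\ell|\le C,\quad F\in\cL .
\]
The constant term of $\ell$ is not restricted. In particular, every constant function belongs to $\cM$, with $C=0$.

The class $\cL$ is stable under sums and products. It is also stable under composition with a fixed function which is $C^1$ near a compact set containing the values. The class $\cM$ is stable under products, and under fixed real powers of its positive elements. Both classes are preserved when a function is lifted by a coordinate projection $K\to K'$.

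\begin{lemm}\label{lemm-M}
If $\varphi\in\cM$, then $|\nabla\varphi|\le C|\varphi|$. If in addition $|\varphi|\le C$, then $\varphi\in\cL$.
\end{lemm}

\begin{proof}
The first assertion is clear. If $\varphi\not\equiv0$ is bounded, then $\ell\le C_1$ on $K$. The affine function $C_1+1-\ell$ is then positive, so
\[
e^{\ell}\,|\nabla\ell\cdot\xi|\le e^{\ell}(C_1+1-\ell)\,|\xi|_u\le e^{C_1}|\xi|_u .
\]
Together with $F\in\cL$, this gives $|\nabla\varphi\cdot\xi|\le C|\xi|_u$.
\end{proof}

\subsection{Construction of charts}

We use the preparation theorem \cite{Par,LR} in the following form, see \cite{CM}.

\begin{theo}\label{theo-prep}
Let $E\subset\RR^j\times\RR$ be subanalytic, and let $\cF$ be a finite set of subanalytic functions on $E$. Then $E$ is a finite disjoint union of subanalytic sets, each of which is either a graph over a subset of $\RR^j$ or a band
\[
\{(w,z):\ w\in\Lambda,\ \alpha(w)<y<\beta(w)\},\qquad y=\sigma(z-\theta(w)).
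\]
Here $\sigma=\pm1$, $0\le\alpha<\beta\le\infty$, and $\Lambda,\theta,\alpha,\beta$ are subanalytic. On a band, each $\varphi\in\cF$ has the form
\begin{equation}\label{prep}
\varphi=c_0(w)\,y^{r_0}\,U(\psi_1,\dots,\psi_l),\qquad\psi_i=c_i(w)\,y^{r_i}.
\end{equation}
The $r_i$ are rational, the $c_i$ are subanalytic, $\psi=(\psi_1,\dots,\psi_l)$ is bounded on the band, and $U$ is analytic and positive near the closure of the range of $\psi$.
\end{theo}

\begin{prop}\label{prop-chart}
Let $E\subset\RR^m\times\RR^k$ be subanalytic, with variables $(b,z)$. Let $\cF$ be a finite set of subanalytic functions on $E$ which contains $z_1,\dots,z_k$. For every $b$, the fibre $E_b$ is, up to a null set, the disjoint union of at most $N$ sets $\Phi(K)$. Each $K\subset\RR^k$ is open and convex, each $\Phi$ is a $C^1$ diffeomorphism onto its image, and the following hold.

{\rm(i)} $\varphi(b,\Phi(\cdot))\in\cM$ for all $\varphi\in\cF$.

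{\rm(ii)} $|\det D\Phi|\approx e^{\ell}$ for an affine function $\ell$ with $|\nabla\ell|\le C$.

{\rm(iii)} $K=\{u:\ g_j(u_1,\dots,u_{j-1})<u_j<h_j(u_1,\dots,u_{j-1}),\ 1\le j\le k\}$. For each $j$, either $g_j,h_j$ are constants, possibly infinite, or they are affine functions with gradients bounded by $C$ and $h_j-g_j\ge\log2$ on $K$.

{\rm(iv)} The first component of $\Phi$ depends only on $u_1$. Either it is affine and $u_1$ ranges over $(0,1)$, or it equals $\theta\pm\omega e^{u_1}$ with constants $\theta\in\RR$ and $\omega>0$.
\end{prop}

\begin{proof}
We argue by induction on $k$. Apply Theorem \ref{theo-prep} with $w=(b,z_1,\dots,z_{k-1})$ and last variable $z_k$. The graphs have null fibres and are discarded. Subdivide the bases, and cut at $y=1$ where $\alpha=0$ and $\beta=\infty$. We may then assume that each band falls under one of the four cases below.

Fix a band. If $k\ge2$, apply the induction hypothesis to $\Lambda$ and to the following functions: the coordinates, $\theta$, $\alpha$, all the coefficients $c_i$ in \eqref{prep}, and also $\beta$ and $\beta-\alpha$ when $\beta$ is finite. Let $\Phi':K'\to\Lambda_b$ be one of the resulting charts, with variable $u'$. All these functions belong to $\cM$ on $K'$. If $k=1$, they are constants, and $K'$ is a point. We extend the chart by
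\[
\Phi(u',u_k)=\big(\Phi'(u'),\ \theta+\sigma y(u',u_k)\big),
\]
where $y$ and the range of $u_k$ are defined as follows.

\smallskip\noindent{\bf Case 1. $0<2\alpha<\beta<\infty$.}
Write $\log\alpha=\ell_\alpha+F_\alpha$ and $\log\beta=\ell_\beta+F_\beta$, with $F_\alpha,F_\beta\in\cL$ bounded by $C_0$. When $k=1$, take $F_\alpha=F_\beta=0$ and $C_0=0$. Put $g_k=\ell_\alpha-C_0$ and $h_k=\ell_\beta+C_0$. Then
\begin{equation}\label{width}
\log2\le\log(\beta/\alpha)\le h_k-g_k\le\log(\beta/\alpha)+4C_0 .
\end{equation}
For $g_k<u_k<h_k$ define
\[
s=\frac{u_k-g_k}{h_k-g_k},\qquad\log y=(1-s)\log\alpha+s\log\beta .
\]
The affine functions $\ell_-=u_k-g_k$ and $\ell_+=h_k-u_k$ are positive on $K$, and
\[
\nabla s=\frac{\ell_+\nabla\ell_--\ell_-\nabla\ell_+}{(\ell_-+\ell_+)^2}.
\]
Hence $|\nabla s\cdot\xi|\le|\xi|_u$. By \eqref{width} we also have $|\nabla s|\le C$, so $s\in\cL$. Since
\[
\log y=u_k+(1-s)(F_\alpha+C_0)+s(F_\beta-C_0),
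\]
we get $y\in\cM$. Moreover $\partial_{u_k}y=y\log(\beta/\alpha)/(h_k-g_k)\approx y$, again by \eqref{width}.

\smallskip\noindent{\bf Case 2. $0<\alpha<\beta\le2\alpha$.}
For $0<u_k<1$ put $y=\alpha+u_k(\beta-\alpha)$. The function $(\beta-\alpha)/\alpha$ belongs to $\cM$ and is bounded by $1$, so it belongs to $\cL$ by Lemma \ref{lemm-M}. Also $u_k\in\cL$. Therefore $\log(y/\alpha)\in\cL$ and $y\in\cM$. Here $\partial_{u_k}y=\beta-\alpha\in\cM$.

\smallskip\noindent{\bf Case 3. $\alpha=0$, $\beta<\infty$.}
For $u_k<0$ put $y=\beta e^{u_k}$.

\smallskip\noindent{\bf Case 4. $\alpha>0$, $\beta=\infty$.}
For $u_k>0$ put $y=\alpha e^{u_k}$.

\smallskip
In every case, $y$ is a positive element of $\cM$, and $u_k\mapsto y$ is an increasing bijection onto $(\alpha,\beta)$. Its derivative is comparable to a positive element of $\cM$. Thus $\Phi$ is a triangular diffeomorphism onto the part of the band above $\Phi'(K')$, and (ii) and (iii) hold. Property (iv) is read off from the four cases when $k=1$, and is inherited when $k\ge2$.

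It remains to check (i). In \eqref{prep}, the functions $c_iy^{r_i}$ belong to $\cM$. The $\psi_i$ are bounded, so they belong to $\cL$ by Lemma \ref{lemm-M}. Hence $\log U(\psi)\in\cL$ and $\varphi\in\cM$. There are finitely many bands, exponents and functions $U$, so all constants are independent of $b$.
\end{proof}

Each chart is a product in the direction of its first variable.

\begin{lemm}\label{lemm-product}
Let $K$, $\Phi$, $\ell$ be as in Proposition \ref{prop-chart}. There are coordinates $(\tau,s)\in I\times S$ on $K$, where $\tau=u_1$ and $I$ is an interval, in which $e^{\ell}du=J(\tau,s)\,d\tau\,ds$ and
\begin{equation}\label{flow}
|\partial_\tau\log J|\le C,\qquad|\partial_\tau\varphi|\le C|\varphi|\quad\text{for }\varphi\in\cM .
\end{equation}
\end{lemm}

\begin{proof}
For $j\ge2$, put $s_j=u_j$ if $g_j,h_j$ are constants, and $s_j=(u_j-g_j)/(h_j-g_j)$ otherwise. By (iii), $(\tau,s)$ ranges over a product of intervals. In the first case $\partial_\tau u_j=0$. In the second,
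\[
\partial_\tau u_j=(1-s_j)\,\partial_\tau g_j+s_j\,\partial_\tau h_j .
\]
By induction on $j$ we get $|\partial_\tau u|\le C$, and the second bound in \eqref{flow} follows from Lemma \ref{lemm-M}. Finally $J=e^\ell\prod(h_j-g_j)$, the product being over the indices of the second kind. Since $h_j-g_j\ge\log2$, the first bound follows.
\end{proof}

\subsection{Decomposition of a Gibbs measure}\label{s-dec}

Let $(\Omega_b,V_b)$ be a subanalytic family with $e^{-V_b}$ integrable. The sets $\Omega_b$ may be unbounded. We omit the index $b$. The measure $e^{-V}dx$ is the image of $e^{-t}dt\,dx$ on the epigraph
\[
E=\{(t,x):\ x\in\Omega,\ t>V(x)\}
\]
under the projection $(t,x)\mapsto x$. Apply Proposition \ref{prop-chart} to $E$, with $k=n+1$ and with $t$ as the \emph{first} coordinate. We obtain
\begin{equation}\label{sum}
e^{-V}dx=\sum_i\nu_i,
\end{equation}
with at most $N$ terms, one for each chart. Write a chart as $\Phi(u)=(t(u_1),x(u))$. For Borel functions $h\ge0$ we have
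\begin{equation}\label{model}
\int h\,d\nu_i\approx\int_Kh(x(u))\,d\tilde\nu(u),\qquad d\tilde\nu=e^{-t(u_1)+\ell(u)}du .
\end{equation}
The components of $x(u)$ belong to $\cM$. By (iv), there are three types of charts. With $y=\omega e^{u_1}$, they are
\[
\text{(a)}\ \ t\text{ affine and bounded},\qquad\text{(b)}\ \ t=\theta+y,\qquad\text{(c)}\ \ t=\theta-y .
\]
For types (a) and (b), the finite measure $\tilde\nu$ is log-concave. For type (c) it is not, but $y$ is bounded on $K$. Indeed, by \eqref{flow}, $J$ decreases at most like a power of $y$, so $e^{y}J$ could not be integrable on an unbounded range of $y$. This bound on $y$ depends on $b$.

\section{Isoperimetric inequalities}\label{s3}

In this section $V$ is a fixed polynomial with $e^{-V}$ integrable, and the constants may depend on $V$. We use the decomposition of Subsection \ref{s-dec} with $\Omega=\RR^n$. The first step is a Cheeger inequality with the weight $\jx$, which already gives the non-coercive case. The second step gains a factor $V$. The two are combined with the Euclidean isoperimetric inequality in the last step.

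\subsection{Weighted Cheeger inequality}

\begin{prop}\label{prop-weight}
For $f\in C^1(\RR^n)$,
\[
\inf_c\int|f-c|\,d\mu\le C\int\jx|\nabla f|\,d\mu .
\]
In particular, if $f$ vanishes on a set of $\mu$-measure at least $\frac12$, then
\begin{equation}\label{hardy}
\int|f|\,d\mu\le C\int\jx|\nabla f|\,d\mu .
\end{equation}
\end{prop}

\begin{proof}
On a chart of type (c), the function $t$ is bounded, so $\tilde\nu$ is comparable to $e^\ell du$. Thus on every chart $\tilde\nu$ is comparable to a finite log-concave measure. By Lemma \ref{lemm-M}, the function $F(u)=f(x(u))$ satisfies $|\nabla F|\le C\jx|\nabla f|$. Lemma \ref{lemm-convex}(2) and \eqref{model} give constants $c_i$ such that
\[
\int|f-c_i|\,d\nu_i\le C\int\jx|\nabla f|\,d\nu_i .
\]
Choose a ball $B$ with $\nu_i(B)>0$ for all $i$, and let $c$ be the mean of $f$ on $B$. The density of $\mu$ is bounded above and below on $B$. By the usual $L^1$ Poincar\'e inequality on $B$,
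\[
|c_i-c|\,\nu_i(B)\le\int|f-c_i|\,d\nu_i+\int_B|f-c|\,e^{-V}dx\le C\int\jx|\nabla f|\,d\mu .
\]
Summation over $i$ gives the first assertion. If $f$ vanishes on a set of measure at least $\frac12$, then $|c|\le2\int|f-c|\,d\mu$, and \eqref{hardy} follows.
\end{proof}

\subsection{Gain of one moment}

\begin{prop}\label{prop-moment}
Assume that $V$ is coercive, and put $W=1+V-\min V$. For $f\in C^1(\RR^n)$,
\begin{equation}\label{ubound}
\int W|f|\,d\mu\le C\int\jx|\nabla f|\,d\mu+C\int|f|\,d\mu .
\end{equation}
\end{prop}

\begin{proof}
It is enough to prove the inequality for each $\nu_i$. On the epigraph we have $W\le t+C$. So there is nothing to prove on a chart on which $t$ is bounded above.

The other charts are of type (b), and the interval $I$ of Lemma \ref{lemm-product} is unbounded above. There $\tilde\nu=w\,d\tau\,ds$ with $w=e^{-\theta-y}J$ and $y=\omega e^\tau$. By \eqref{flow}, there is $\tau_0\in I$ such that
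\[
-\partial_\tau w\ge\tfrac12\,y\,w\qquad\text{for }\tau\ge\tau_0 .
\]
Let $\chi(\tau)$ be $0$ for $\tau\le\tau_0$, be $1$ for $\tau\ge\tau_0+1$, and be affine in between. Put $G=\chi\,|f(x(\tau,s))|$. For fixed $s$ and any $\tau_1>\tau_0$,
\[
\frac12\int_{\tau_0}^{\tau_1}y\,G\,w\,d\tau\le-\int_{\tau_0}^{\tau_1}G\,\partial_\tau w\,d\tau\le\int_{\tau_0}^{\tau_1}|\partial_\tau G|\,w\,d\tau ,
\]
because the boundary term at $\tau_1$ is non-positive. By \eqref{flow}, $|\partial_\tau G|\le C\jx|\nabla f|+|f|$. Let $\tau_1\to\infty$ and integrate in $s$. Since $W\le Cy$ for $\tau\ge\tau_0$, and $W\le C$ for $\tau\le\tau_0+1$, we obtain \eqref{ubound}.
\end{proof}

\subsection{Proof of Theorem \ref{theo1}}

We may assume $P(A)<\infty$. Denote by $dP_A=Z^{-1}e^{-V}d|D1_A|$ the perimeter measure. By mollification, \eqref{hardy} and \eqref{ubound} apply to Lipschitz functions which are constant outside a ball. They also apply to $f=g1_A$, where $g$ is Lipschitz with compact support. In that case $|\nabla f|\,d\mu$ is replaced by $|g|\,dP_A+1_A|\nabla g|\,d\mu$. Fix a Lipschitz function $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

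\smallskip\noindent{\bf Step 1. The bound $P(A)\ge c\,a/R(a)$, for every $V$.}
Let $r\ge R(\frac12)$. Inequality \eqref{hardy} for $f=\chi(|x|/r)1_A$ gives
\[
a-T(r)\le C\,r\,P(A)+C\,T(r).
\]
Taking $r=R(\delta a)$ with a small constant $\delta>0$, we find $a\le C\,R(\delta a)P(A)$.

Next, let $M>1$. Apply \eqref{hardy} to the function equal to $0$ for $|x|\le r$, to $1$ for $|x|\ge Mr$, and to $\log(|x|/r)/\log M$ in between. This gives
\[
T(Mr)\le\frac{C}{\log M}\,T(r),\qquad r\ge R(\tfrac12).
\]
For $M$ large, it follows that $R(\delta a)\le MR(a)$. This proves the claim, and with it \eqref{iso} in the non-coercive case.

\smallskip\noindent{\bf Step 2. The tails.}
Let $d$ be the degree of $V$ and $r\ge1$. Let $x_r$ minimize $V$ on the sphere $|x|=r+1$. On the ball of radius $r^{-d}$ about $x_r$ we have $V\le m(r+1)+C$. Hence
\begin{equation}\label{tail}
T(r)\ge c\,r^{-nd}e^{-m(r+1)} .
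\end{equation}
If $V$ is coercive of order $p$, then $W\ge c\jx^p$. Together with \eqref{tail}, this yields
\begin{equation}\label{radius}
\log\frac1{T(r)}\approx r^p\quad\text{for large }r,\qquad R(a)\approx\Big(\log\frac1a\Big)^{1/p}\quad\text{for }a\le\tfrac12 .
\end{equation}

\smallskip\noindent{\bf Step 3. The coercive case.}
By Step 1, we may assume that $a$ is small. Put $\Theta=\log\frac1a$. Apply \eqref{ubound} to $f=\chi(|x|/r)\jx^{-1}1_A$ and let $r\to\infty$. We get
\[
\int_A\frac W\jx\,d\mu\le C\,P(A)+C\int_A\frac{d\mu}\jx .
\]
Since $W\to\infty$, the part of the last integral outside a fixed ball $B$ is absorbed on the left. For small $a$, the relative isoperimetric inequality in $B$ gives $\mu(A\cap B)\le CP(A)$. Therefore
\begin{equation}\label{key}
\int_A\frac W\jx\,d\mu\le C\,P(A).
\end{equation}

Suppose that $p\le1$. At least half of the mass of $A$ lies in $\{|x|\le R(a/2)\}$. On this set, $W/\jx\ge c\jx^{p-1}\ge c\,\Theta^{1-1/p}$ by \eqref{radius}. So \eqref{key} gives \eqref{iso}.

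Suppose that $p>1$. Then $W/\jx\ge cW^{1-1/p}$. Put $S=\Theta/(4n)$ and $A'=A\cap\{W\le S\}$. If $\mu(A')\le a/2$, then \eqref{key} again gives \eqref{iso}.

Otherwise, the Lebesgue measure of $A'$ satisfies $|A'|\ge c\,a$, because the density of $\mu$ is bounded. Let $g=\chi(W/S)$. On the support of $g$, the density of $\mu$ is at least $c\,e^{-2S}$. Also $|x|\le CS^{1/p}$ there, so $|\nabla g|\le C\Theta^d$. The Sobolev inequality for the $BV$ function $g1_A$ gives
\[
c\,a^{1-\frac1n}\le|A'|^{1-\frac1n}\le C\,|D(g1_A)|(\RR^n)\le C\,a^{-\frac1{2n}}\big(P(A)+\Theta^da\big).
\]
For small $a$ it follows that $P(A)\ge c\,a^{1-\frac1{2n}}$, which is stronger than \eqref{iso}.

\smallskip\noindent{\bf Step 4. Optimality.}
The set $\{|x|>r\}$ has measure $T(r)$ and perimeter $-T'(r)$.

In the coercive case, suppose that $-T'(r)\ge Mr^{p-1}T(r)$ for all large $r$. Then $T(r)\le Ce^{-Mr^p/p}$, which contradicts \eqref{radius} if $M$ is large. So $-T'(r)\le Mr^{p-1}T(r)$ along a sequence $r\to\infty$, and $r^{p-1}\approx(\log\frac1{T(r)})^{1-1/p}$.

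In the non-coercive case, $T(r)\ge c\,r^{-nd}$ by \eqref{tail}. The same argument gives $-T'(r)\le(nd+1)T(r)/r$ along a sequence $r\to\infty$. This completes the proof of Theorem \ref{theo1}.\qed

\subsection{Proof of Corollary \ref{coro1}}

The implication from (1) to (2) holds for every measure, see \cite{BGL}. If (2) holds, then $T(r)\le Ce^{-\varepsilon r^q}$, and \eqref{tail} gives (3).

If (3) holds, then $V$ is coercive of some order $p\ge q$. Theorem \ref{theo1} yields
\[
P(A)\ge c\,a\Big(\log\frac1a\Big)^{1-1/q},\qquad a=\mu(A)\le\tfrac12 .
\]
For $q=1$ this is Cheeger's isoperimetric inequality, which implies \eqref{PI}. For $q=2$ it is the Gaussian isoperimetric inequality up to a constant, which implies \eqref{LSI}. Both implications are classical, see \cite{BGL,Mil2}.\qed

\section{Uniform spectral bounds}\label{s4}

The constants in Section \ref{s3} depend on $V$ at two points: the use of Lemma \ref{lemm-convex}(2), and the bound for $y$ on charts of type (c). On a bounded domain, the first can be replaced by Lemma \ref{lemm-convex}(1), whose constant is universal. The second is avoided by transporting the mass to the lowest values of $t$. In this section all constants are independent of $b$.

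\subsection{Estimate on the charts}

We prove Theorem \ref{theo2}(1). Translations and dilations can be included among the parameters of the family. It is therefore enough to treat a family with $\Omega_b\subset\{|x|\le1\}$, and to prove \eqref{cheeger} with $D_b$ replaced by $1$.

Fix a chart of Subsection \ref{s-dec}. Let $f\in C^1(\Omega_b)$ and $F(u)=f(x(u))$. The components of $x(u)$ are bounded by $1$, so they belong to $\cL$ by Lemma \ref{lemm-M}. Consequently,
\begin{equation}\label{grad}
|\nabla F(u)\cdot\xi|\le C\,|\nabla f(x(u))|\,|\xi|_u .
\end{equation}
We call a subset $K^*\subset K$ \emph{good} if, for all $f$,
\begin{equation}\label{good}
\inf_c\int_{K^*}|F-c|\,d\tilde\nu\le C\int_{K^*}|\nabla f(x(u))|\,d\tilde\nu .
\end{equation}
In view of \eqref{sum} and Proposition \ref{prop-chart}(ii), it suffices to divide each $K$, up to a null set, into at most two good sets.

For charts of types (a) and (b), the measure $\tilde\nu$ is log-concave. So $K$ itself is good, by \eqref{grad} and Lemma \ref{lemm-convex}(1).

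Consider a chart of type (c), and let $(y_-,y_+)$ be the range of $y$. Recall that $y_+<\infty$. In the coordinates $(y,s)$,
\[
d\tilde\nu=e^{-\theta}\,w\,dy\,ds,\qquad w=e^yJ/y .
\]
By \eqref{flow}, there is a constant $y_0\ge1$ such that
\begin{equation}\label{growth}
\tfrac12\,w\le\partial_yw\le\tfrac32\,w,\qquad|\partial_yF|\le C|\nabla f|\qquad\text{for }y\ge y_0 .
\end{equation}

Every slab $K\cap\{y'<y<y''\}$ with $y''-y'\le y_0$ is good. Indeed, it is convex, and \eqref{grad} remains true for its own norm. On the slab, $\tilde\nu$ is comparable to a constant multiple of $e^\ell du$, so Lemma \ref{lemm-convex}(1) applies. In particular, $K\cap\{y<y_0\}$ is good.

It remains to treat $K^1=K\cap\{y>y_1\}$, where $y_1=\max\{y_-,y_0\}$. We may assume that $y_+-y_1>1$, since otherwise $K^1$ is a good slab. We may also assume that the right-hand side of \eqref{good} for $K^1$ is finite. The slab $K^2=K\cap\{y>y_+-1\}$ is good. Let $c$ be a median of $F$ on it, so that
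\begin{equation}\label{top}
\int_{K^2}|F-c|\,d\tilde\nu\le C\int_{K^2}|\nabla f|\,d\tilde\nu .
\end{equation}
Put $G=|F-c|$ and $\zeta(y)=\min\{1,y_+-y\}$. For almost every $s$, \eqref{growth} shows that $G(\cdot,s)$ is absolutely continuous on $[y_1,y_+]$, and
\[
\frac12\int_{y_1}^{y_+}G\zeta w\,dy\le\int_{y_1}^{y_+}G\zeta\,\partial_yw\,dy\le\int_{y_1}^{y_+}|\partial_y(G\zeta)|\,w\,dy .
\]
Here the boundary term vanishes at $y_+$ and is non-positive at $y_1$. Hence
\[
\int_{y_1}^{y_+}G\,w\,dy\le C\int_{y_1}^{y_+}|\nabla f|\,w\,dy+3\int_{y_+-1}^{y_+}G\,w\,dy .
\]
Integrating in $s$ and using \eqref{top}, we conclude that $K^1$ is good. This proves part (1).

\subsection{Proof of Theorem \ref{theo2}}

It remains to prove \eqref{weyl}. Suppose that a finite measure $\nu$ satisfies \eqref{cheeger}, with a constant $\kappa$ in place of $CD_b$. Let $f\in C^1\cap L^2(\nu)$, and let $c$ be a median of $f$. The $C^1$ function $(f-c)|f-c|$ has median $0$, so
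\[
\int(f-c)^2d\nu\le2\kappa\int|f-c|\,|\nabla f|\,d\nu .
\]
By the Cauchy--Schwarz inequality, and because the mean minimizes the quadratic deviation,
\begin{equation}\label{L2}
\int f^2d\nu\le4\kappa^2\int|\nabla f|^2d\nu\qquad\text{whenever }\int f\,d\nu=0 .
\end{equation}

The non-empty intersections of the sets $\Omega_b$ with open cubes, equipped with the restrictions of $V_b$, form a subanalytic family. Let $N_1$ and $C_1$ be its constants in part (1). Place $\Omega_b$ in a cube of side $2D_b$, and divide this cube into $j^n$ equal cubes. Then $e^{-V_b}dx$ is a sum of at most $N_1j^n$ measures $\nu_i$, each of which satisfies \eqref{L2} with $\kappa=2\sqrt n\,C_1D_b/j$.

Let $k\ge N_1j^n$. Any space $H$ of dimension $k+1$ contains some $f\ne0$ with $\int f\,d\nu_i=0$ for all $i$. Summing \eqref{L2} over $i$, we obtain
\[
\lambda_k(b)\ge\frac{j^2}{16\,n\,C_1^2D_b^2}.
\]
For $k\ge N_1$, take for $j$ the integer part of $(k/N_1)^{1/n}$. Then $j\ge\frac12(k/N_1)^{1/n}$, and \eqref{weyl} follows. The proof of Theorem \ref{theo2} is complete.\qed

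\end{document}
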